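# The Cohen–Lenstra–Gerth heuristics in the presence of roots of unity

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $F$ be a global field with no real place that contains a primitive $\ell$-th root of unity. We determine, unconditionally, the distribution of $(1-\sigma)\mathrm{Cl}(L)[\ell^\infty]$ as $L$ ranges over the cyclic degree $\ell$ extensions of $F$. This settles the case $\mu_{2\ell}\subset F$ excluded from Smith's theorem. The distribution depends on the number of roots of unity in $F$. For quadratic extensions of $\mathbb Q(i)$ and cyclic cubic extensions of $\mathbb Q(\sqrt{-3})$ it is Malle's distribution. For hyperelliptic curves over any fixed finite field of odd order it has Garton's moments.

## 1. Introduction

### Previous results

Malle [Ma] found that the Cohen–Lenstra heuristics fail numerically when the base field contains roots of unity. Garton [Ga] computed the limit of the symplectic matrix model of Friedman and Washington [FW] for odd $\ell$. If the base field has exactly $\ell^\xi$ roots of unity of $\ell$-power order, the $H$-moment of this limit is $|\wedge^2(H/\ell^\xi H)|$. For $\xi=1$ the limit is Malle's distribution. General conjectures are in [LST] and [SW].

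The underlying problem is to prove that class groups over a *fixed* global field obey such a law. To my knowledge this has not been done for any field. The best results are as follows.

* For the odd part of class groups of quadratic extensions of $\mathbb F_q(t)$, the distribution is known in limits where $q\to\infty$ [Ac, EVW, LST]. Landesman and Levy [LL] compute the $H$-moment when $q$ is large in terms of $H$. This does not determine the distribution for any fixed $q$.
* For the $\ell$-part in cyclic extensions of degree $\ell$, Gerth [Ge] predicted the law of $(1-\sigma)\mathrm{Cl}$. Smith [Sm] proved this prediction over every number field **not containing $\mu_{2\ell}$**; see also [FK, KP]. Under that hypothesis no correction for roots of unity appears.
* In the excluded case, Morgan and Smith [MS] found extra symmetries of class groups. Liu [Li] computed weighted moments of $2\mathrm{Cl}[2^\infty]$ over $\mathbb F_q(t)$ as $q\to\infty$. Gorokhovsky and Liu [GL] determined the distribution of the 4-rank for fixed $q$.

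For related recent work over a fixed $\mathbb F_q(t)$, on Chowla's conjecture, see [KPS].

### The new theorem

Let $\ell$ be a prime. Let $F$ be a global field with no real place that contains a primitive $\ell$-th root of unity. Put
$$\ell^n=|\mu_{\ell^\infty}(F)|,\qquad \xi=n(\ell-1)-1.$$
Put $u=[F:\mathbb Q]/2$ for a number field and $u=0$ for a function field. We have $\xi\geq1$ unless $\ell=2$ and $\sqrt{-1}\notin F$.

Let $R=\mathbb Z_\ell[\zeta]$, where $\zeta$ has order $\ell$. Take the uniformizer $\pi=\zeta-\zeta^{-1}$ for odd $\ell$, and $\pi=2$ for $\ell=2$. Then $\ell^nR=\pi^{\xi+1}R$.

A nontrivial character $\chi:G_F\to\langle\zeta\rangle$ cuts out a field $L$, with a generator $\sigma$ of $\mathrm{Gal}(L/F)$ satisfying $\chi(\sigma)=\zeta$. Put
$$A_\chi=(1-\sigma)\mathrm{Cl}(L)[\ell^\infty],\qquad \mathrm{rk}_kA_\chi=\dim_{\mathbb F_\ell}\pi^{k-1}A_\chi/\pi^kA_\chi .$$
Here $\mathrm{Cl}=\mathrm{Pic}^0$ for function fields, and $A_\chi$ is a finite $R$-module.

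Fix a finite set $S_0$ of finite places and local characters $\chi_v:G_{F_v}\to\langle\zeta\rangle$ for $v\in S_0$. Let $\mathcal X(X)$ be the set of nontrivial $\chi$ with these local components and with conductor of norm at most $X$.

Let $P_k(e\mid d)$ be the probability that a uniformly random $(d+u)\times d$ matrix over $\mathbb F_\ell$ has nullity $e$, where its top $d\times d$ block is required to be

* symmetric, if $k<\xi$ and either $\ell=2$ or $k$ is even;
* alternating, if $k<\xi$ and both $\ell$ and $k$ are odd;
* arbitrary, if $k\geq\xi$.

Finally, put
$$p(d)=\frac{\ell^{-ud}}{|\mathrm{GL}_d(\mathbb F_\ell)|}\times\begin{cases}\ell^{d(d-1)/2}\prod_{i>u}(1+\ell^{-i})^{-1},&\xi\geq1,\\ \prod_{i>u+d}(1-\ell^{-i}),&\xi=0.\end{cases}$$

**Theorem 1.** *For all $d_1\geq\dots\geq d_K\geq0$,*
$$\lim_{X\to\infty}\frac{\#\{\chi\in\mathcal X(X):\mathrm{rk}_kA_\chi=d_k\text{ for }k\leq K\}}{\#\mathcal X(X)}=p(d_1)\prod_{k=1}^{K-1}P_k(d_{k+1}\mid d_k).$$

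This Markov chain reaches $0$ almost surely, so the theorem determines the limiting distribution of $A_\chi$ itself.

**Corollary 2.** *Fix any odd prime power $q$, and put $\xi=v_2(q-1)-1$. Let $f\in\mathbb F_q[t]$ be a random monic squarefree polynomial of degree $2g+1$, and let $C_f$ be the curve $y^2=f(t)$. As $g\to\infty$, the group $2\,\mathrm{Pic}^0(C_f)(\mathbb F_q)[2^\infty]$ converges in distribution. The limit $A$ has Garton's moments:*
$$\mathbb E\,|\mathrm{Surj}(A,H)|=|\wedge^2(H/2^\xi H)|\quad\text{for every finite abelian 2-group }H.$$

**Corollary 3.** *Suppose $\xi=1$. Then an $R$-module $A$ with $\mathrm{rk}_1A=d$ occurs with Malle's probability*
$$\frac{\prod_{i=u+1}^{u+d}(\ell^i-1)}{\ell^{d(u+1)}|A|^u|\mathrm{Aut}_RA|}\prod_{i>u}(1+\ell^{-i})^{-1}.$$
*This covers quadratic extensions of $\mathbb Q(i)$, cyclic cubic extensions of $\mathbb Q(\sqrt{-3})$, and Corollary 2 for $q\equiv5\pmod 8$.*

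The prime $\ell$ here equals the degree of the extension. The conjectures for the odd part of class groups of quadratic extensions remain open.

### Method

We present $A_\chi$ by a matrix of Fox derivatives, using Koch's presentations [Ko] and arithmetic Milnor invariants as in [Mo]. The idea of varying several primes over a cube is Smith's. There are three further ingredients.

1. We lift Frobenius elements *at random* to a free pro-$\ell$ group. This replaces the construction of governing fields (§5).
2. We prove an exact reciprocity law that measures how far the matrix is from being Hermitian (§3). We then equidistribute this defect together with the matrix (§7).
3. For $\ell=2$, a second specialization of the reciprocity law controls the diagonal (§8).

**Conventions.** The involution $\zeta\mapsto\zeta^{-1}$ sends $\pi$ to $\varepsilon\pi$, with $\varepsilon=\pm1$. A star denotes conjugate transpose, and $\delta_j$ is a coordinate vector. We write $|\mathfrak a|$ for the norm, $\mathbf e$ for the complex exponential of period 1, and $\mathcal L=\log\log X$. We fix a large integer $K$. Implied constants may depend on everything that is fixed. From §6 until §9.2 we assume $\xi\geq1$.

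## 2. A presentation of the Galois group

Enlarging $S_0$ only partitions the family. So assume that $S_0$ is nonempty, that it contains the places above $\ell$, and that $\mathcal O_{S_0}$ is principal. A *prime* will mean a finite place outside $S_0$. Identify $\mu_\ell$ with $\mathbb F_\ell$.

Let $D_v$ be the maximal pro-$\ell$ quotient of $G_{F_v}$. For finite $\Sigma'\supset S_0$, let $G_{\Sigma'}$ be the Galois group of the maximal pro-$\ell$ extension unramified outside $\Sigma'$. We use the following standard facts [Ko, NSW].

* **(F1)** $D_v$ has a minimal presentation with $d_v$ generators and one relator $\rho_v$. Here $d_v=2+[F_v:\mathbb Q_\ell]$ if $v\mid\ell$, and $d_v=2$ otherwise. The exponent sums of $\rho_v$ are divisible by $\ell^n$. For a prime $P$, one has $\rho_P=\sigma_P\tau_P\sigma_P^{-1}\tau_P^{-|P|}$, where $\tau_P$ generates inertia and $\sigma_P$ is a Frobenius.
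* **(F2)** $H^1(G_{\Sigma'},\mathbb F_\ell)=\mathcal O_{\Sigma'}^\times/\ell$ has dimension $|\Sigma'|+u$. Its image in $\bigoplus_{v\in\Sigma'}H^1(D_v,\mathbb F_\ell)$ is its own annihilator.
* **(F3)** $H^2(G_{\Sigma'},\mathbb F_\ell)$ embeds in $\mathrm{Br}(\mathcal O_{\Sigma'})[\ell]$. Hence it embeds in $\bigoplus_{v\in\Sigma'}H^2(D_v,\mathbb F_\ell)$, and the local invariants of each class sum to zero.

Replacing $\rho_v$ or $\tau_P$ by a power, we arrange that evaluation at $\rho_v$ is the local invariant.

For $v\in S_0$, choose generators $\gamma_{v,0},\dots,\gamma_{v,d_v-1}$ of $D_v$ as follows. If $\chi_v\neq1$, those with index $a\geq1$ lie in $\ker\chi_v$. If $\chi_v=1$, they lie in inertia; then $\gamma_{v,0}$ has exponent sum zero in $\rho_v$.

Let $\Sigma$ consist of $S_0$ and all primes of norm at most $2X$, and put $G=G_\Sigma$. Choose a decomposition group at each $v\in\Sigma$. Since $\mathcal O_{S_0}$ is principal, we can choose elements $g_i$ in the decomposition groups at $S_0$ whose images minimally generate $G_{S_0}$. By (F2), the $g_i$ and the $\tau_P$ minimally generate $G$. Write $G=\mathfrak F/\mathfrak N$, with $\mathfrak F$ the free pro-$\ell$ group on these generators.

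Choose lifts of all $\sigma_P$ and $\gamma_{v,a}$ to $\mathfrak F$, and denote them by the same letters. Each $\rho_v$ becomes an element of $\mathfrak N$. The group $\mathfrak N/\mathfrak N^\ell[\mathfrak N,\mathfrak F]$ is dual to $H^2(G,\mathbb F_\ell)$. So (F3) says that the $\rho_v$ normally generate $\mathfrak N$ and that
$$\prod_{v\in\Sigma}\rho_v\in\mathfrak N^\ell[\mathfrak N,\mathfrak F].\tag{2.1}$$

The exponent sum of $\tau_P$ defines a character $\psi_P:G\to\mathbb Z/\ell^n$, unramified outside $S_0\cup\{P\}$. Call $P$ *split* if $\psi_P$ vanishes on $D_v$ for all $v\in S_0$.

Suppose $P$ splits completely in $F((\mathcal O_{S_0}^\times)^{1/\ell^n})$. Class field theory then gives a character of order $\ell^n$ that is totally ramified at $P$, unramified elsewhere, and trivial at $S_0$. It kills the $g_i$, so it is a unit multiple of $\psi_P$. Thus the split primes contain a fixed Chebotarev set of positive density.

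## 3. The reciprocity law

### 3.1. Fox calculus

Let $t$ be a continuous character of $\mathfrak F$ with values in a commutative local pro-$\ell$ ring with involution, such that $\bar t=t^{-1}$. For each generator $j$ write $t(j)=1+T_j$. The universal example has coefficient ring $\mathbb Z_\ell[[T_j]]$. We abbreviate the index $\tau_P$ to $P$.

Define a row vector $c(g)$ and a square matrix $z(g)$, indexed by the generators, by $c(j)=\delta_j$, $z(j)=0$, and
$$c(gh)=c(g)+t(g)c(h),\qquad z(gh)=z(g)+z(h)+c(g^{-1})^*c(h).$$
They are the entries of the representation
$$g\longmapsto\begin{pmatrix}1&c(g^{-1})^*&z(g)\\0&t(g)&c(g)\\0&0&1\end{pmatrix}.$$
Let $T$ be the column $(T_j)$. Checking on generators and products gives
$$c(g)T=t(g)-1,\qquad z(g)+z(g)^*+c(g)^*c(g)=\mathrm{diag}(\text{exponent sums of }g).\tag{3.1}$$
If $t(w)=1$, then
$$c(gwg^{-1})=t(g)c(w),\qquad z(gwg^{-1})=z(w)+c(g^{-1})^*c(w)-c(w)^*c(g^{-1}).\tag{3.2}$$
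Suppose $(t,c)$ takes the values $(t_0,a)$ at $\tau$ and $(t_1,b)$ at $\sigma$. For $w=\sigma\tau\sigma^{-1}\tau^{-1}$, expanding $\sigma\tau=w\tau\sigma$ gives
$$\begin{aligned}c(w)&=(1-t_0)b+(t_1-1)a,\\ z(w)&=t_0\bar t_1a^*b+(1-\bar t_0-t_1)b^*a+(\bar t_1-1)a^*a+(t_0-1)b^*b.\end{aligned}\tag{3.3}$$

**Lemma 4.** *There are $\lambda_v\in1+\ell\mathbb Z_\ell$ and, over $\mathbb Z_\ell[[T_j]]$, units $f_v$, elements $\omega_{vw}$ and row vectors $E_v$, with the following property. Let $t$ factor through $G$. Put $x_v=c(\rho_v)$ and $Q=\sum_{v,w}\omega_{vw}x_v^*x_w$. Then*
$$\sum_vf_vx_v=0,\qquad Q+Q^*=-\sum_v\lambda_vx_v^*x_v,\tag{3.4}$$
$$\sum_v\lambda_vz(\rho_v)+\sum_v(E_v^*x_v-x_v^*E_v)=Q.\tag{3.5}$$

*Proof.* By (2.1), every open normal subgroup of $\mathfrak F$ contains a finite product $\prod_\alpha h_\alpha\rho_{v(\alpha)}h_\alpha^{-1}$ in which each $v$ occurs $\lambda_v\equiv1\pmod\ell$ times. Put
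$$f_v=\sum_{v(\alpha)=v}t(h_\alpha),\quad E_v=\sum_{v(\alpha)=v}c(h_\alpha^{-1}),\quad \omega_{vw}=\sum_{\substack{\alpha<\alpha'\\v(\alpha)=v,\ v(\alpha')=w}}t(h_\alpha^{-1}h_{\alpha'}).$$
By (3.2), the value of $c$ on the product is $y=\sum f_vx_v$, and the value of $z$ is the difference of the two sides of (3.5). Also $y^*y=\sum\lambda_vx_v^*x_v+Q+Q^*$. Let the subgroup shrink to $1$, and pass to a subsequence along which all the coefficients converge. ∎

### 3.2. The matrix of a character

Let $\chi\in\mathcal X(X)$ be ramified at the primes $P_1,\dots,P_r$, listed by increasing norm with a fixed rule for ties. Take $t=\chi$. Keep only the coordinates indexed by the $g_i$ and the $P_i$; we call these the *columns*. This kills $\tau_P$ and $\rho_P$ for every other prime $P$.

For $P=P_i$, put $\gamma_{P,0}=\tau_P$ and $\gamma_{P,1}=\sigma_P\tau_P^{-e}$, with $e$ chosen so that $\chi(\gamma_{P,1})=1$. The relator $\rho_P$ has the same form in these generators.

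Let $B$ be the matrix with rows $c(\gamma_{v,a})$, for $v\in S_0\cup\{P_1,\dots,P_r\}$ and $a\geq1$. By (F1) and (F2), it has $u$ more rows than columns. There is one row for each $P=P_i$, and
$$B_{Pj}=c_j(\sigma_P)-\delta_{Pj}\frac{\chi(\sigma_P)-1}{T_P},\qquad BT=0.$$
Modulo $\pi$, this is the Rédei matrix.

**Proposition 5.** *If $\xi\geq1$, the matrices $Y,\Theta,J$ over $R$ defined in (3.7) below satisfy*
$$Y^*B-B^*Y+\pi B^*\Theta B=\pi^\xi J.\tag{3.6}$$
*Moreover:*

1. *The row $Y_P$ equals $\lambda_P\overline{\chi(\tau_P)}\delta_P-\bar T_PE_P$. In particular $Y_P\equiv\delta_P\pmod\pi$.*
2. *$\Theta$ is diagonal modulo $\pi$. The form $\pi B^*\Theta B$ is anti-Hermitian on vectors killed by the rows at $S_0$.*
3. *$J$ is symmetric modulo $\pi$. Up to a matrix of rank at most $|S_0|$, its reduction is diagonal, with entry at $P$ a unit times $(|P|-1)/\ell^n$.*

*Proof.* Fix $v$. In the free group on the symbols $\gamma_{v,a}$, with character $\chi$, let $\beta=(\beta_a)$ and $\kappa=(\kappa_{ab})$ be the values of $c$ and $z$ at $\rho_v$. Let $n_a$ be the exponent sums of $\rho_v$, and let $C$ have rows $C_a=c(\gamma_{v,a})$. The defining recursions give
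$$x_v=\beta C,\qquad z(\rho_v)=C^*\kappa C+\sum_an_az(\gamma_{v,a}).$$
We have $\beta_a\equiv n_a\equiv0\pmod\pi$. By (3.1),
$$\kappa+\kappa^*=\mathrm{diag}(n_a)-\beta^*\beta\equiv0\pmod{\pi^2}.$$

The entries $\beta_0$ and $\kappa_{00}$ can be computed after killing the generators with $a\geq1$, which turns $\rho_v$ into $\gamma_{v,0}^{n_0}$. If $\chi_v=1$, both entries vanish. Otherwise, with $t_0=\chi(\gamma_{v,0})$,
$$\beta_0=0,\qquad \kappa_{00}=n_0t_0/(t_0-1)\in\pi^\xi R.$$

Let $\kappa^+$ be the strictly upper triangular part of $\kappa$. Let $\kappa'$ be $\kappa-\kappa^++(\kappa^+)^*$ with its $(0,0)$ entry replaced by zero. Then $\kappa'$ is supported on $a,b\geq1$, is divisible by $\pi$, and is diagonal modulo $\pi^2$. Restoring the index $v$, define
$$\begin{aligned}Y_{v,a}&=\lambda_v\sum_{b<a}\overline{\kappa^v_{ba}}\,c(\gamma_{v,b})+\overline{\beta^v_a}E_v,\\ \pi\Theta_{(v,a),(w,b)}&=\delta_{vw}\lambda_v\kappa'^{\,v}_{ab}-\omega_{vw}\overline{\beta_a^v}\beta_b^w,\\ \pi^\xi J&=-\sum_v\lambda_v\Big(\kappa^v_{00}\,c(\gamma_{v,0})^*c(\gamma_{v,0})+\sum_an^v_az(\gamma_{v,a})\Big).\end{aligned}\tag{3.7}$$
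Then (3.6) is a rearrangement of (3.5).

At a prime $P$, we have $n_0=1-|P|$, $n_1=0$ and $z(\tau_P)=0$. Formula (3.3) gives $\beta_1=-T_P$, $\kappa_{01}=\chi(\tau_P)$ and $\kappa_{11}=T_P$. This proves (1), (3) and the first claim of (2). Finally, (3.4) shows that $\pi B^*\Theta B$ plus its adjoint equals $\sum_{v\in S_0,\,a\geq1}\lambda_vn_a^vB_{v,a}^*B_{v,a}$. ∎

## 4. Typical characters and their class groups

Let $X_0$ be the least power of 2 exceeding $\exp\exp\sqrt{\mathcal L}$. A prime is *small* if $|P|\leq X_0$, and *large* otherwise. A *dyadic interval* is $(x,2x]$ with $x$ a power of 2. For $a=1,2,3$, the *window* $I_a$ consists of the split primes in those dyadic intervals with
$$8^{a-4}\mathcal L\leq\log\log x\leq2\cdot8^{a-4}\mathcal L.$$
Call $\chi$ *typical* if the following hold, with suitable fixed constants.

* **(T1)** $r\ll\mathcal L$, only $O(\sqrt{\mathcal L})$ of the $P_i$ are small, and the large $P_i$ lie in distinct dyadic intervals.
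* **(T2)** Each window contains $\gg\mathcal L$ of the $P_i$. Also $\gg\mathcal L$ of the $P_i$ satisfy $|P_i|\not\equiv1\pmod{\ell^{n+1}}$.
* **(T3)** No nonzero $\mathbb F_\ell$-valued character that is unramified outside $S_0$ and the small $P_i$ is locally trivial at every large $P_i$.

We use Landau's character sum bound in a weak form. There are $C,\delta>0$ such that every ramified finite order Hecke character $\theta$ modulo $\mathfrak m$ satisfies
$$\sum_{|\mathfrak a|\leq y}\theta(\mathfrak a)\ll|\mathfrak m|^Cy^{1-\delta}.\tag{4.1}$$
For function fields this follows from Weil's theorem.

**Lemma 6.** *We have $\#\mathcal X(X)\asymp X(\log X)^{\ell-2}$, and a proportion $1-o(1)$ of these characters are typical.*

*Proof.* A character is specified by its values on the $g_i$, the squarefree product $\mathfrak a=\prod P_i$, and $\ell-1$ choices at each $P_i$. Its conductor has norm $\asymp|\mathfrak a|$. This gives the stated order of magnitude without local conditions. By Kummer theory and weak approximation, the local conditions can be met by multiplying by a character from a fixed finite set. So the order of magnitude is the same with them.

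For nonnegative multiplicative $f$, supported on squarefree ideals and bounded on primes, there is the standard bound
$$\sum_{|\mathfrak a|\leq y}f(\mathfrak a)\ll\frac y{\log y}\exp\sum_{|P|\leq y}\frac{f(P)}{|P|}.\tag{4.2}$$
(See [HT, Theorem 01]; the proof uses only Chebyshev's bound.) Take $f(P)=\ell-1$, multiplied by $2$ or $1/2$ on the relevant set of primes. This gives (T2) and the two counts in (T1). The proportion of $\chi$ with two large primes in one dyadic interval is $\ll\sum_{2^a\geq X_0}a^{-2}=o(1)$.

For (T3), fix the product $\mathfrak s$ of the small $P_i$, subject to (T1). There are $\exp O(\sqrt{\mathcal L})$ characters $\theta$ to consider. By (4.1), a nontrivial power of $\theta$ has $L$-function $O(\log2|\mathfrak s|)$ on $(1,2]$. (The finitely many unramified characters cause no difficulty.) Evaluating at $1+1/\log X$ gives
$$\sum_{|P|\leq X,\ \theta\text{ trivial at }P}|P|^{-1}\leq\mathcal L/\ell+O(\sqrt{\mathcal L}).$$
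Apply (4.2) with $y=X/|\mathfrak s|=X^{1-o(1)}$, and sum over $\theta$ and $\mathfrak s$. The number of exceptions is at most $X(\log X)^{-1/\ell+o(1)}$. ∎

Write $o=P_r$, and let $B^\circ$ be $B$ with row and column $o$ deleted. By (3.4), row $o$ of $B$ is an $R$-linear combination of the other rows. The *cokernel* of a matrix will mean the quotient by its row span.

The next lemma is a version of a comparison in [MS].

**Lemma 7.** *If $\chi$ is typical, then $A_\chi\cong\mathrm{coker}\,B^\circ$.*

*Proof.* Put $\mathbb D=\mathbb Q_\ell/\mathbb Z_\ell$, and let $G_F$ act on $\mathbb T=R[1/\ell]/R$ through $\chi$. Consider
$$0\to\mathbb D\to\mathbb D[\mathrm{Gal}(L/F)]\to\mathbb T\to0.$$
Shapiro's lemma and Tate's theorem $H^2(F,\mathbb D)=0$ give
$$H^1(F,\mathbb T)=H^1(L,\mathbb D)/\mathrm{res}\,H^1(F,\mathbb D),$$
and likewise locally. As $L/F$ is cyclic, the restricted characters are exactly the $\sigma$-invariant ones.

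Let $\mathrm{Sel}\subset H^1(F,\mathbb T)$ consist of the classes that come locally from unramified characters of $L$. Unramified characters of a local field extension descend to the base. So the local condition is triviality if $\chi_v\neq1$, and being unramified if $\chi_v=1$. At an inert place these two conditions agree.

In both cases the condition says that a cocycle vanishes on the $\gamma_{v,a}$ with $a\geq1$. A cocycle on the free group has the form $g\mapsto c(g)x$, with $x$ a column over $\mathbb T$. If $Bx=0$, it kills the relators. Each class has a unique representative with $x_o=0$. Hence $\mathrm{Sel}$ is the kernel of $B^\circ$ over $\mathbb T$, which is dual to $\mathrm{coker}\,B^\circ$.

We claim that each class in $\mathrm{Sel}$ comes from an everywhere unramified character of $L$. Represent it by $\theta$. Choose local characters $\eta_v$ of $F_v$, almost all zero, with $\theta_v-\mathrm{res}\,\eta_v$ unramified. By class field theory, some global character agrees with every $\eta_v$ on inertia provided that $\sum\eta_v$ kills the global units of $F$. (For a function field these are the nonzero constants.)

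For a unit $e$, reciprocity in $L$ gives $\ell\sum\eta_v(e)=\sum\theta_v(e)=0$. We may add a multiple of the local component $\chi_P$ to $\eta_P$ at each ramified prime. By (T3), these local components span the characters of the units modulo $\ell$-th powers. This proves the claim.

Thus $\mathrm{Sel}$ is dual to $(1-\sigma)\mathrm{Cl}(L)[\ell^\infty]$, with $\mathrm{Pic}(L)\otimes\mathbb Z_\ell$ in place of $\mathrm{Cl}(L)[\ell^\infty]$ for a function field. In that case (T3) gives a ramified prime of degree prime to $\ell$. The prime above it is $\sigma$-invariant, so $\mathrm{Pic}$ and $\mathrm{Pic}^0$ give the same module. ∎

## 5. Equidistribution of Milnor invariants

For a set $S$ of primes and distinct $i,j\in S$, let $\mu_{ij}\in\mathbb F_\ell$ be the coefficient of $\prod_{s\in S\setminus\{i,j\}}T_s$ in the universal series $c_j(\sigma_i)$.

**Proposition 8.** *The decomposition groups and lifts in §2 can be chosen so that the following holds. Let $2\leq m\leq K$. Let primes $Q_1,\dots,Q_m$ range over distinct dyadic intervals $(x_s,2x_s]$ with $X_0\leq x_s\leq X$. Suppose that either*

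* *(a) $m=2$, $x_1<x_2$, and $\varphi=\mathbf e(a\psi_{Q_1}(\sigma_{Q_2})/\ell^n)$ with $\ell^n\nmid a$; or*
* *(b) $m\geq3$, $\log x_m\geq(\log x_s)^3$ for $s<m$, and $\varphi=\mathbf e(a\mu_{Q_mQ_1}/\ell)$ with $\ell\nmid a$ and $S=\{Q_1,\dots,Q_m\}$.*

*Let $f_1,\dots,f_m$ be functions bounded by 1, with $f_s$ independent of $Q_s$. Then for all $y\leq X$ and $C>0$,*
$$\sum_{|Q_1\cdots Q_m|\leq y}\varphi\,f_1\cdots f_m\ll_C x_1\cdots x_m\exp(-\mathcal L^C).$$

*Proof.* On positive integers $k$, the indicator of $k\leq y$ has the form $\int k^{it}w(t)\,dt$ with $\int|w|\ll\log2y$ [IK, Lemma 13.11]. So we may drop the cutoff.

(a) Let $\theta_Q=\mathbf e(a\psi_Q/\ell^n)$, a Hecke character of conductor $\ll|Q|$. Call the sum $\mathcal S$. For a positive integer $k$, Hölder's inequality gives
$$|\mathcal S|^k\ll x_1^{k-1}\Big|\sum_{Q}\alpha_Q\sum_{|\mathfrak b|\leq(2x_2)^k}\alpha'_{\mathfrak b}\theta_Q(\mathfrak b)\Big|,$$
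with $|\alpha_Q|\leq1$ and $|\alpha'_{\mathfrak b}|\leq k!$. Apply Cauchy–Schwarz in $\mathfrak b$, and use (4.1) for $\theta_Q\bar\theta_{Q'}$ with $Q\neq Q'$. This gives
$$|\mathcal S|^k\ll x_1^{k-1}x_2^{k/2}\big(x_1x_2^k+x_1^{O(1)}x_2^{k(1-\delta)}\big)^{1/2}.$$
For a large fixed $k$ we get $\mathcal S\ll x_1^{1-1/2k}x_2$, which suffices.

(b) Conjugate the decomposition groups at the primes by independent Haar random elements of $G$. Then choose each lift $\sigma_P$ independently and Haar randomly in its coset of $\mathfrak N$.

By $m$ applications of Cauchy–Schwarz, the $2^m$-th power of $|\mathrm{avg}\,\varphi f_1\cdots f_m|$ is at most the Gowers box average
$$\Box=\mathop{\mathrm{avg}}_{Q_s^0,Q_s^1\ (s<m)}\Big|\mathop{\mathrm{avg}}_{Q_m}\Phi(\sigma_{Q_m})\Big|^2.$$
Here $\Phi(g)=\mathbf e\big(\frac a\ell\sum_{\mathbf b\in\{0,1\}^{m-1}}(-1)^{|\mathbf b|}\mu_{\mathbf b}(g)\big)$, and $\mu_{\mathbf b}(g)$ is the coefficient of $\prod_{s=2}^{m-1}T_{Q_s^{b_s}}$ in $c_{Q_1^{b_1}}(g)$. Note that $\Box$ does not involve the $f_s$.

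Terms with some $Q_s^0=Q_s^1$ contribute $O(X_0^{-1/2})$. Fix any other choice, and let $\Sigma'$ consist of $S_0$ and these $2m-2$ primes. Condition on the decomposition groups at these primes. Let $\mathfrak F'$ be the quotient of $\mathfrak F$ that kills the $\tau_P$ with $P\notin\Sigma'$. Then $\Phi$ factors through a quotient of $\mathfrak F'$ of bounded order.

Average $\Phi$ over the fibres of $\mathfrak F'\to G_{\Sigma'}$, and then over conjugacy. The result is a class function $\widetilde\Phi$ on a quotient $\mathrm{Gal}(F'/F)$ of bounded order. The random variables $\Phi(\sigma_{Q_m})$ are independent, with means $\widetilde\Phi(\mathrm{Frob}_{Q_m})$.

Consider the commutator
$$w=[\tau_{Q^0_{m-1}},[\dots,[\tau_{Q_2^0},\tau_{Q_1^0}]\dots]].$$
By (3.3), $c_{Q_1^0}(w)=\prod_{s=2}^{m-1}T_{Q_s^0}$ and $c_{Q_1^1}(w)=0$. Therefore $\Phi(wg)=\mathbf e(a/\ell)\Phi(g)$ for all $g$. It follows that $\Phi$, and hence $\widetilde\Phi$, is orthogonal to every one-dimensional character.

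For an irreducible representation $\Pi$ of $\mathrm{Gal}(F'/F)$ of dimension greater than one, we have
$$\sum_{Q_m}\mathrm{tr}\,\Pi(\mathrm{Frob}_{Q_m})\ll x_m\exp(-c\sqrt{\log x_m}).$$
For function fields this follows from Weil's theorem, since $\Pi$ has no geometric invariants. For number fields, $\ell$-groups are monomial, so all the Artin $L$-functions here are Hecke $L$-functions. In its standard zero-free region, $\zeta_{F'}$ has at most one zero, counted with multiplicity. It is divisible by $L(s,\Pi)^{\dim\Pi}$, so $L(s,\Pi)$ has no zero there. Since $\log|\mathrm{disc}\,F'|\ll(\log x_m)^{1/3}$, the prime number theorem [IK, Theorem 5.13] gives the bound.

Hence $\mathbb E\,\Box\ll\exp(-c\sqrt{\log X_0})$. There are only $(\log X)^{O(1)}$ choices of $m$, $a$ and the intervals. So for some outcome of the random choices, every $\Box$ is $\ll(\log X)^{O(1)}\exp(-c\sqrt{\log X_0})$. This is $\ll\exp(-\mathcal L^C)$ for every $C$. ∎

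Fix such a presentation, and fix the objects of Lemma 4. They are the same for all $\chi\in\mathcal X(X)$. From now on we label the ramified primes of $\chi$ by their positions $1,\dots,r$, so that different characters can be compared.

The *data* of $\chi$ are the following. All indices run over $S_0$, the $g_i$ and the $P_i$.

* The values of $\chi$ on the generators, and the residues of $\lambda_v$ and $|P_i|$ modulo $\ell^{K+n}$.
* The coefficients, modulo $\ell^{K+n}$, of the monomials of degree at most $K$ in the universal series $c_j(\sigma_P)$, $E_{vj}$, $\omega_{vw}$ and, for $v\in S_0$, $c_j(\gamma_{v,a})$ and $z_{jj'}(\gamma_{v,a})$.

The *support* of a datum is the set of primes occurring among its indices or in its monomial. Once the values of $\chi$ on the generators are fixed, a datum is a function of the primes in its support alone.

The *base frame* of $\chi$ records $r$, the dyadic intervals of the $P_i$, the data with support of size at most one, and the residues $\psi_P(\sigma_Q)\bmod\ell$ with $P$ or $Q$ small. It determines whether $\chi$ is typical and whether it satisfies the local conditions. The *frame* records in addition the *linking numbers* $\psi_{P_a}(\sigma_{P_b})\bmod\ell$ for large primes with $a<b$.

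Given a set $S$ of positions, call a datum *low* if its support does not contain $S$. An *$S$-class* is the set of typical characters in $\mathcal X(X)$ with a given frame and given low data.

The total number of frames, sets $S$ and $S$-classes is $\exp(\mathcal L^{O(1)})$. Call a quantity *negligible* if it is $O_C(X\exp(-\mathcal L^C))$ for every $C$. A sum of negligible quantities over all these objects is then negligible.

**Corollary 9.** *The following sums over $\chi$ are negligible.*

1. *The sum of a nontrivial additive character of the linking numbers, over a given typical base frame.*
2. *The sum of $\mathbf e(a\mu_{ij}/\ell)$ over an $S$-class. Here $\ell\nmid a$, $3\leq|S|\leq K$, the set $S$ lies in the windows, and $i$ lies in a later window than the rest of $S$.*
3. *For $\ell=2$ and $n\geq2$, the sum of $\mathbf e(\psi_j(\sigma_i)/4)$ over an $\{i,j\}$-class, where $j<i$ are large.*

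*Proof.* In (1), let $S$ be a pair whose linking number occurs in the character. In each case fix the primes outside $S$. Apart from the bound on the conductor, every remaining condition and factor omits a prime of $S$, with one exception. In (3) the parity of $\psi_j(\sigma_i)$ is prescribed. Detecting this by characters leaves the two phases $\mathbf e(\pm\psi_j(\sigma_i)/4)$.

Apply Proposition 8, and then sum over the fixed primes. The product of the left endpoints of all $r$ intervals is at most $X$, so the total is $\ll e^{O(r)}X\exp(-\mathcal L^C)$. ∎

## 6. The matrix modulo $\pi$

Fix the base frame of a typical character. Call the large primes other than $o$ the *main* indices, and let $N\asymp\mathcal L$ be their number. The other $o(N)$ rows and columns of $B^\circ$ are *side* rows and columns.

Modulo $\pi$, the base frame determines $Y$, $J$, and the side rows and columns. By (3.6) it also determines $B_{PQ}-B_{QP}$ for large $P,Q$. The diagonal is determined from the other entries by $B(T/\pi)=0$. Thus the frame determines $B$ modulo $\pi$.

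When the linking numbers are uniformly random,
$$B^\circ\equiv B_0+\Xi\pmod\pi,$$
where $B_0$ is fixed and $\Xi$ is a uniformly random symmetric matrix on the main indices. The diagonal of $\Xi$ comes from the linking numbers with $o$. By Corollary 9(1) and Fourier inversion, using this model changes the distribution of frames by $o(1)$ in total variation. Modulo $\pi$, identity (3.6) survives the deletion of $o$ and holds for every $\Xi$.

### 6.1. The kernel

In this subsection we work over $\mathbb F_\ell$. Let $\mathcal K=\ker B^\circ$, and let $\mathcal U$ be the kernel of the side rows.

**Lemma 10.** *The probability that $\dim\mathcal K=d$ is $p(d)+o(1)$. Given this event, let $V_0$ be a random basis of $\mathcal K$. Then the entries $(V_0^TJV_0)_{\alpha\beta}$ are asymptotically uniform and independent, where $\alpha\leq\beta$ for odd $\ell$ and $\alpha<\beta$ for $\ell=2$.*

*Proof.* Column vectors are $\mathbb F_\ell$-valued Galois characters. By (F2) and (T3), localization at $S_0$ and the small primes is surjective. So the side rows are independent. They remain independent after deleting column $o$, because they kill $T/\pi$. Therefore $\dim\mathcal U=N-u$.

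Let $\mathcal U_0\subset\mathcal U$ consist of the vectors with zero main part. It has dimension $o(N)$, and (T3) gives $\mathcal K\cap\mathcal U_0=0$.

Let $\mathcal K_1\subset\mathcal U$ have dimension $e$ and meet $\mathcal U_0$ trivially. The restriction of $\Xi$ to $\mathcal K_1$ is uniform among the maps to $\mathbb F_\ell^N$ that induce a symmetric form on $\mathcal K_1$. By (3.6), the restriction of $-B_0$ is such a map. Hence
$$\Pr(\mathcal K_1\subset\mathcal K)=\ell^{-Ne+e(e-1)/2}.\tag{6.1}$$
So the expected number of $e$-dimensional subspaces of $\mathcal K$ is at most, and tends to,
$$m_e=\ell^{e(e-1)/2-ue}/|\mathrm{GL}_e(\mathbb F_\ell)|.$$
Möbius inversion on subspaces, dominated convergence, and Euler's identity give
$$\Pr(\dim\mathcal K=d)\to\sum_{f\geq0}(-1)^f\ell^{\binom f2}\binom{d+f}{d}_{\!\ell}m_{d+f}=m_d\sum_{f\geq0}\frac{(-\ell^{-u-1})^f}{\prod_{i=1}^f(1-\ell^{-i})}=p(d).$$

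The same inversion shows that, given its dimension, $\mathcal K$ is uniform among the subspaces of $\mathcal U$ meeting $\mathcal U_0$ trivially. So $V_0$ is within $o(1)$ of uniform on $\mathcal U^d$. By (T2) and Proposition 5(3), $J$ has rank $\gg N$ on $\mathcal U$. Any nonzero combination of the stated entries is therefore a quadratic form in $V_0$ of rank $\gg N$, and its normalized Gauss sum tends to zero. ∎

### 6.2. The Schur complement

Fix $d$, a frame with $\dim\mathcal K=d$, and a basis $V_0$. Since $\mathcal K$ injects into the main coordinates, we can choose $d$ main *pivot columns* on which $V_0$ is invertible.

The left kernel of $B^\circ$ modulo $\pi$ has dimension $d+u$ and contains $YV_0$. It also injects into the main coordinates, because the side rows are independent. Choose $d+u$ main *pivot rows* onto which it projects isomorphically. We take the first $d$ to be the pivot columns.

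The block of $B^\circ$ outside the pivot rows and columns is invertible over $R$. Let $\Gamma$ be its inverse, extended by zero. Let $V_1$ be a fixed lift of the pivot entries of $V_0$, extended by zero. Define
$$V=(1-\Gamma B)V_1,\qquad b=BV.$$
Then $V\equiv V_0$ and $b\equiv0\pmod\pi$. The matrix $b$ vanishes outside the pivot rows and row $o$, and row $o$ is a combination of the others. By Lemma 7, $A_\chi\cong\mathrm{coker}\,b$.

Modulo $\pi$, let $W^T$ consist of the last $u$ pivot rows of $1-B\Gamma$, and put $U^T=-V^TJ\Gamma$. The columns of $YV$ and $W$ form a basis of the left kernel. The *pattern* of a main index $P$ is the triple of rows
$$(V_P,W_P,U_P)\in\mathbb F_\ell^d\times\mathbb F_\ell^u\times\mathbb F_\ell^d.$$

For split $P,Q$, the rows at $S_0$ vanish modulo $\pi$ in columns $P$ and $Q$. So (3.6) gives $B_{PQ}\equiv B_{QP}\pmod\pi$. Call $P$ and $Q$ *unlinked* if this residue is zero.

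**Lemma 11.** *Fix $d$ and $c>0$. Outside an event of probability $o(1)$, the following hold.*

1. *For every choice of $V_0$ and pivots, every pattern occurs $\gg N$ times in each window.*
2. *Any collection of at most $K$ subsets of the windows, each containing at least $cN$ main indices, has distinct, pairwise unlinked representatives.*

*Proof.* (1) We use a union bound over vectors, in the style of [Wo]. Call a vector *balanced* if, on each window, it takes each value with frequency within $\eta$ of $1/\ell$. Here $\eta$ is a small constant depending on $d$. By Hoeffding's inequality, the unbalanced vectors form a proportion at most $e^{-c'N}$.

By Fourier inversion, it suffices to show that every nontrivial combination $y=YVa+Wa'+Ua''$ is balanced. Put $x=Va''\in\mathcal K$. Since $\Gamma B$ is the identity on the nonpivot columns of $B^\circ$, the row $y^TB^\circ+x^TJ$ has at most $d$ nonzero entries. There are $O(N^d)$ possibilities for this row. We bound the probability that a bad pair $(x,y)$ exists.

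Suppose $x=0$. Then $y$ is a nonzero left kernel vector, so its main part is nonzero. A given such vector lies in the left kernel with probability at most $\ell^{-N}$. There are at most $\ell^{N+o(N)}e^{-c'N}$ unbalanced candidates.

Suppose the main parts of $x$ and $y$ are independent. Then $(\Xi x,\Xi y)$ takes any given value with probability at most $\ell^{1-2N}$. There are at most $\ell^{2N+o(N)}e^{-c'N}$ candidates with $y$ unbalanced.

In the remaining case, $x\neq0$ and $y-\alpha Yx$ is supported on the side rows for some scalar $\alpha$. Then $x^TJ$ is a combination of side rows, up to $d$ entries. At most $\ell^{N-\mathrm{rank}J+o(N)}$ vectors $x$ have this property. Each lies in $\mathcal K$ with probability at most $\ell^{-N}$.

In all three cases the total probability is $o(1)$.

(2) Fix a small $\delta>0$. By Hoeffding's inequality and a union bound, with probability $1-o(1)$ the following holds: between any two disjoint sets of at least $\delta N$ such indices, at least a proportion $1/2\ell$ of the pairs are unlinked.

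Shrink the given sets so that they are disjoint. All but $K\delta N$ elements of the first set are unlinked with at least a proportion $1/2\ell$ of each other set. Choose one, restrict the other sets accordingly, and repeat. ∎

## 7. The higher digits

Put $\Theta^\flat=\pi\Theta/2$ for odd $\ell$. For $\ell=2$, let $\Theta^\flat$ be the strictly upper triangular part of $\Theta-\Theta^T$. In both cases $\Theta^\flat\equiv0\pmod\pi$. Define
$$h=V^*Y^*b+b^*\Theta^\flat b,\qquad \nu=V^*JV,$$
and let $b'$ consist of the last $u$ pivot rows of $b$. Proposition 5(2) and (3.6) give
$$h-h^*=\pi^\xi\nu.$$
The rows of $h$ are combinations of the rows of $b$, with coefficient matrix congruent to $V_0^T$ modulo $\pi$. Hence $\binom h{b'}$ has the same row span as $b$, and its cokernel is $A_\chi$.

Let $\mathcal M$ be the compact group of pairs $(h,b')$ of these sizes with $h\equiv0$ and $b'\equiv0\pmod\pi$, and with $\nu=(h-h^*)/\pi^\xi$ integral. For $k\geq1$, let $\mathcal M^k$ be the subgroup on which $h,b',\nu$ vanish modulo $\pi^k$. If $\ell=2$, we also require the diagonal of $h$ to vanish modulo $2^{k+1}$.

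The quotient $\mathcal M^k/\mathcal M^{k+1}$ has the following free coordinates over $\mathbb F_\ell$.

* For odd $\ell$: the matrices $h/\pi^k$ and $\nu/\pi^k$, each equal to $\varepsilon^k$ times its transpose, and $b'/\pi^k$.
* For $\ell=2$: the entries of $h/2^k$ and $\nu/2^k$ above the diagonal, $b'/2^k$, and the *diagonal coordinates* $h_{\alpha\alpha}/2^{k+1}$.

The coordinates on $\mathcal M/\mathcal M^1$ are the entries of $\nu$ listed in Lemma 10 and, if $\ell=2$, the diagonal coordinates $h_{\alpha\alpha}/2$.

**Proposition 12.** *Choose a random typical $\chi\in\mathcal X(X)$ with $\dim\mathcal K=d$, and a random basis $V_0$. As $X\to\infty$, the pair $(h,b')$ equidistributes in $\mathcal M/\mathcal M^{K-1}$.*

### 7.1. Variation within a class

Let $0\leq k\leq K-2$. Let $S$ be a set of $m=k+2$ main indices that are not pivots. Take two characters in one $S$-class, with the same choices of $V_0$, $V_1$ and pivots. Write $\Delta$ for the difference between their values of any quantity.

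Suppose the indices of one of our universal series contain exactly $e$ elements of $S$. Its coefficients of degree less than $m-e$ are low. In degree $m-e$, the only coefficient that need not be low is that of the product of the missing variables. Since every $T_j$ specializes into $\pi R$,
$$\Delta(\text{value of the series})\equiv0\pmod{\pi^{m-e}}.\tag{7.1}$$
The frame determines each $\chi(\sigma_P)$. So the formulas of §3 give
$$\Delta B\equiv\pi^kZ,\qquad \Delta Y\equiv0,\quad\Delta\Theta\equiv0,\quad\Delta J\equiv0\pmod{\pi^{k+1}}.\tag{7.2}$$
Here $Z$ is a matrix over $\mathbb F_\ell$ supported on the off-diagonal part of $S\times S$, with
$$Z_{ij}=\Delta\mu_{ij}\prod_{s\in S\setminus\{i,j\}}(T_s/\pi).$$
The product is a unit determined by the frame. Taking differences in (3.6) and in $BT=0$ gives
$$Z^T=\varepsilon^kZ,\qquad Z(T/\pi)=0.\tag{7.3}$$
If $k=0$, then $Z=0$, because the frame determines $B$ modulo $\pi$.

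Modulo $\pi^{k+1}$ we now have $\Delta V\equiv-\pi^k\Gamma ZV$ and $\Delta b\equiv\pi^k(1-B\Gamma)ZV$. Both $b$ and $V^*Y^*B$ vanish modulo $\pi$, and $J$ is symmetric modulo $\pi$. Also $\Delta(b^*\Theta^\flat b)\equiv0\pmod{\pi^{k+2}}$. It follows that, modulo $\pi^{k+1}$,
$$\Delta h\equiv\pi^kV^TZV,\quad \Delta b'\equiv\pi^kW^TZV,\quad \Delta\nu\equiv\pi^k(U^TZV+V^TZU).\tag{7.4}$$
In particular, $\Delta(h,b')\in\mathcal M^k$ when $k\geq1$.

For $\ell=2$ we need one more digit on the diagonal. Put $M=Y^TB$ and $\mathfrak c_s=(\Gamma^TM\Gamma)_{ss}\bmod2$. The next lemma is proved in §8.

**Lemma 13.** *Let $\ell=2$. Suppose the primes in $S$ are split and pairwise unlinked, and that $U$ vanishes on $S$. Let $v$ be column $\alpha$ of $V$, and let $v_S$ be its restriction to $S$ modulo 2. Then, modulo $2^{k+2}$:*

1. *If $v_S=0$, then $\Delta h_{\alpha\alpha}\equiv0$.*
2. *If $k\geq1$, $v_S=\delta_i+\delta_j$ and $\mathfrak c_i=\mathfrak c_j$, then $\Delta h_{\alpha\alpha}\equiv2^{k+1}Z_{ij}$.*
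3. *If $k=0$, $S=\{i,j\}$ and $v_S=\delta_i$, then $\Delta h_{\alpha\alpha}\equiv\Delta\psi_j(\sigma_i)$.*

### 7.2. Proof of Proposition 12

Let $\Psi$ be a nontrivial character of $\mathcal M/\mathcal M^{K-1}$. Let $k\geq0$ be least such that $\Psi$ is trivial on $\mathcal M^{k+1}$, and put $\mathcal M^0=\mathcal M$. We show that $\Psi(h,b')$ has mean $o(1)$.

If $k=0$ and $\Psi$ involves no diagonal coordinate, this is Lemma 10. Otherwise, fix a frame satisfying Lemma 11 and a basis $V_0$. It suffices to find a set $S$ such that the sum of $\Psi$ over each $S$-class is negligible.

*Case 1: $k\geq1$, and $\Psi|_{\mathcal M^k}$ involves no diagonal coordinate.* This includes every remaining case with $\ell$ odd. Take $i\in I_3$ with any chosen pattern, $j\in I_1$ with pattern $(V_j,0,0)$, and $k$ further indices in $I_1$ with pattern zero. By (7.3) and (7.4), $\pi^{-k}(\Delta h,\Delta b',\Delta\nu)$ is congruent to $Z_{ij}$ times
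$$\big(V_i^TV_j+\varepsilon^kV_j^TV_i,\ \ W_i^TV_j,\ \ U_i^TV_j+\varepsilon^kV_j^TU_i\big).$$
As the two patterns vary, these triples span all the coordinates in question. Choose patterns for which $\Psi$ is nontrivial on the triple. On each $S$-class, $\Psi(h,b')$ is then a constant times $\mathbf e(a\mu_{ij}/\ell)$ with $\ell\nmid a$. Apply Corollary 9(2).

*Case 2: $\ell=2$, $k\geq1$, and $\Psi|_{\mathcal M^k}$ involves the diagonal coordinate $\alpha$.* There are three windows and two values of $\mathfrak c$. So two windows each contain $\gg N$ indices with pattern $(\delta_\alpha,0,0)$ and a common value of $\mathfrak c$. Take such an $i$ in the later window and such a $j$ in the earlier one. Add $k$ indices of pattern zero in $I_1$. By Lemma 11(2), we can choose all of these pairwise unlinked.

By (7.4) and Lemma 13, the only coordinate that varies is the diagonal coordinate $\alpha$, and it varies by $Z_{ij}$. Apply Corollary 9(2).

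*Case 3: $\ell=2$, $k=0$, and $\Psi$ involves the diagonal coordinate $\alpha$.* Take unlinked $i\in I_2$ and $j\in I_1$, with patterns $(\delta_\alpha,0,0)$ and zero. By Lemma 13, $\Psi(h,b')$ is a constant times $\mathbf e(\psi_j(\sigma_i)/4)$ on each class. Apply Corollary 9(3). ∎

## 8. Proof of Lemma 13

Here $\ell=2$ and $n\geq2$. Congruences are modulo $2^{k+2}$ unless another modulus is stated. We have $\Delta h_{\alpha\alpha}\equiv\Delta(v^TMv)$, and (3.6) reads
$$M-M^T=2^\xi J-2B^T\Theta B.\tag{8.1}$$
If $k=1$, then (7.3) shows that all off-diagonal entries of $Z$ on $S$ are equal.

**Step 1: the variation of $v$ does not contribute.** With $M'=M+\Delta M$,
$$\Delta(v^TMv)=v^T(\Delta M)v+(\Delta v)^T(M'+M'^T)v+(\Delta v)^TM'\Delta v.$$
Both matrices $B$ kill $v$ modulo 2. So (8.1) gives $(M'+M'^T)v\equiv2^\xi Jv\pmod4$.

If $k=0$, then $\Delta v$ is even, and the last two terms vanish. Let $k\geq1$. The second term is $2^{k+\xi}(U^TZv)_\alpha$, which vanishes because $U$ vanishes on $S$. The third term vanishes if $k\geq2$. If $k=1$, it is $4\sum_s(Zv)_s\mathfrak c_s$, since $M$ is symmetric modulo 2. This is zero in case (1), and it is $4Z_{ij}(\mathfrak c_i+\mathfrak c_j)\equiv0$ in case (2).

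**Step 2: the off-diagonal terms.** Put $C=Z^T\Theta B$ modulo 2. By (7.2) and (8.1), $\Delta(M-M^T)\equiv2^{k+1}(C+C^T)$.

We have $Cv=0$. The diagonal of $C$ is zero, because $\Theta$ is diagonal modulo 2 and $S$ is unlinked. Hence $\sum_{a<a'}(C_{aa'}+C_{a'a})v_av_{a'}=0$ modulo 2. Since $\Delta M\equiv2^kZ\pmod{2^{k+1}}$, we obtain
$$v^T(\Delta M)v\equiv\sum_a(\Delta M_{aa})v_a^2+2^{k+1}\sum_{a<a'}Z_{aa'}v_av_{a'}.\tag{8.2}$$

**Step 3: the diagonal terms.** Write $M_{aa}=\sum_lY_{la}B_{la}$, summed over the rows $l$, and use (7.1).

Let $a\notin S$. Then every $\Delta Y_{la}\equiv0$. Also $\Delta B_{la}\equiv0$ unless $l\in S$. For $l\in S$, the entry $Y_{la}$ is even and $2^{k+1}\mid\Delta B_{la}$. So $\Delta M_{aa}\equiv0$.

Now let $a=i$ be any element of $S$. For a series $w$, write $\langle w\rangle$ for its coefficient of $\prod_{s\in S\setminus\{i\}}T_s$ modulo 2. The rows contribute as follows.

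* Row $i$ contributes $2^{k+1}\Delta\langle c_i(\sigma_i)\rangle$, since $Y_{ii}$ is odd and $\Delta Y_{ii}\equiv0$.
* A row $s\in S\setminus\{i\}$ has $Y_{si}=2E_{si}$ and $B_{si}$ even. It contributes $2^{k+1}E_{si}(0)Z_{si}$, where $E_{si}(0)$ is the constant term.
* A prime row $l\notin S$ contributes zero, since $Y_{li}$ is even, $\Delta Y_{li}\equiv0$ and $2^{k+1}\mid\Delta B_{li}$.
* A row at $S_0$ contributes zero. Both factors are even because $i$ is split, and both differences are divisible by $2^{k+1}$.

For $k\geq1$ the datum $E_{si}(0)$ is low, and for $k=0$ we have $\mu_{si}=0$. So in all cases
$$\Delta M_{ii}\equiv2^{k+1}\Delta\mathcal D_i,\qquad\text{where }\ \mathcal D_i=\langle c_i(\sigma_i)\rangle+\sum_{s\in S\setminus\{i\}}E_{si}(0)\mu_{si}.\tag{8.3}$$

**Step 4: a second specialization.** Choose $p\in S\setminus\{i\}$, and write $\psi_p(\sigma_i)\equiv2\epsilon\pmod4$. We claim that
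$$\mathcal D_i=(\text{a function of the low data})+\begin{cases}\epsilon,&m=2,\\ \mu_{p'i},&m=3,\ S=\{i,p,p'\},\\0,&m\geq4.\end{cases}\tag{8.4}$$

Use the coefficient ring
$$\mathbb F_2[T_s:s\in S\setminus\{i\}]\big/\big(T_p^4,\ T_s^2\ (s\neq p)\big).$$
Let $t(\tau_s)=1+T_s$ for these $s$, and let $t$ be trivial on all other generators. Since $n\geq2$, this character factors through $G$.

Let $[w]$ be the coefficient in $w$ of the degree $m$ monomial $T_p\prod_{s\in S\setminus\{i\}}T_s$. The identity $\binom a2+\binom{-a}2=a^2$, applied to group elements, gives
$$[w+\bar w]=\langle w\rangle.$$
We apply $[\,\cdot\,]$ to the $(i,i)$ entry of (3.5). Only coordinate $i$ is involved, so primes outside $S$ contribute nothing.

Put $b_s=c_i(\sigma_s)$. For $s\neq i$, this series has no constant term, because $S$ is unlinked. Its coefficients are low in degrees below $m-2$. Note also that the involution preserves the set of variables in a monomial and does not lower degrees. The contributions are as follows.

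*The places $l\in S_0$.* The character $t$ is trivial on $D_l$, because $S$ is split. All exponent sums are divisible by 4. So $x_l=0$, and the local matrix $\kappa$ for this character is alternating modulo 2, by (3.1). Thus $z(\rho_l)=w+\bar w$, with
$$w=\sum_{a<a'}\kappa_{aa'}\overline{c_i(\gamma_{l,a})}\,c_i(\gamma_{l,a'}).$$
Neither factor has a constant term, so $\langle w\rangle$ involves only low data.

*The prime $i$.* Here $t_1=t(\sigma_i)=1+\epsilon T_p^2$. By (3.3),
$$x_i=\epsilon T_p^2,\qquad z(\rho_i)=\bar t_1b_i+t_1\bar b_i+\epsilon T_p^2.$$
This contributes $\langle b_i\rangle$, plus $\epsilon$ if $m=2$.

*The primes $s\in S\setminus\{i\}$.* By (3.3), $x_s=T_sb_s$ and $z(\rho_s)=T_s\bar b_sb_s$. If $m=2$, the contribution is zero. Otherwise, data that are not low can occur only through the terms of degrees $(m-2,1)$ and $(1,m-2)$ in $\bar b_sb_s$. In degree $m-2$, the series $b_s$ and $\bar b_s$ agree up to low data. So these terms cancel if $m\geq4$. If $m=3$, we get $T_s$ times the square of the linear part of $b_s$. Summed over $s$, this contributes $\mu_{p'i}$.

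*The terms involving $E$.* They contribute $\big\langle\sum_{s\neq i}\bar E_{si}T_sb_s\big\rangle$. Up to low data, this is $\sum_{s\neq i}E_{si}(0)\mu_{si}$.

*The term $Q$.* Every $x_s$ with $s\in S$ vanishes to order at least 2. Its coefficients are low below degree $m-1$, and those of the $\omega$'s are low below degree $m-2$. So $[Q]$ involves only low data.

Adding these contributions proves (8.4).

**Conclusion.** Insert (8.3) and (8.4) into (8.2). Case (1) gives zero. In case (2), $\Delta\mathcal D_i+\Delta\mathcal D_j=0$: both terms vanish if $m\geq4$, and they are equal if $m=3$. What remains is $2^{k+1}Z_{ij}$. Case (3) gives $2\Delta\epsilon\equiv\Delta\psi_j(\sigma_i)$. ∎

## 9. Proofs of the main results

### 9.1. The Markov chain

Let $\mathcal H(d,k)$ be the group of $(d+u)\times d$ matrices over $\pi^kR$ whose top block $h$ satisfies $h\equiv h^*\pmod{\pi^\xi}$. If $M$ is Haar random in this group, then $\pi^{-k}M\bmod\pi$ is the random matrix that defines $P_k(\cdot\mid d)$.

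**Lemma 14.** *Condition on $\pi^{-k}M\bmod\pi$, and suppose it has nullity $e$. Then*
$$\mathrm{coker}\,M\cong(R/\pi^k)^{d-e}\oplus\mathrm{coker}\,M',$$
*with $M'$ Haar random in $\mathcal H(e,k+1)$.*

*Proof.* For $k\geq\xi$, take the usual Schur complement. Let $k<\xi$. After a change of basis, acting on $h$ by congruence, the first $e$ columns of $\pi^{-k}M$ vanish modulo $\pi$. Then so do the first $e$ rows.

Choose $d-e$ rows that form an invertible block of $\pi^{-k}M$ with the last $d-e$ columns. Call the other $e+u$ rows pivots. Let $V$ be the $d\times e$ matrix with top block the identity such that $MV$ vanishes outside the pivots. Let $M'$ consist of $V^*hV$ and the last $u$ pivot rows of $MV$. It lies in $\mathcal H(e,k+1)$ and has the same row span as $MV$.

Let $l>k$. Adding $\pi^lZ\in\mathcal H(d,l)$ to $M$ changes $M'$ by $\pi^lW^TZV$ modulo $\pi^{l+1}$. Here $W$ is the basis of the left kernel modulo $\pi$ that is the identity on the pivots. This linear map is onto $\mathcal H(e,l)/\mathcal H(e,l+1)$: prescribe the first $e$ columns of $Z$ on the pivots, and take them to be zero elsewhere. So each digit of $M'$ is uniform, given the preceding digits of $M$. ∎

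*Proof of Theorem 1 for $\xi\geq1$.* Lemmas 6, 7 and 10 give the law $p$ of $\mathrm{rk}_1A_\chi$. We have $\mathcal M=\mathcal H(d,1)$. By Proposition 12, given $\mathrm{rk}_1A_\chi=d$, the module $A_\chi/\pi^{K-1}$ is asymptotically distributed as $(\mathrm{coker}\,M)/\pi^{K-1}$ for Haar random $M\in\mathcal M$. Apply Lemma 14 repeatedly. Since $K$ was arbitrary, the theorem follows. ∎

### 9.2. The case $\xi=0$

For number fields this is the setting of Smith's theorem. We include it so that Corollary 2 covers every odd $q$. Here $\ell=2$, and §§2, 4 and 5 are unchanged.

In the proof of Proposition 5, move the terms $\kappa^v_{aa}B_{v,a}^TB_{v,a}$ with $v\in S_0$ into $J$. This gives
$$Y^TB-B^TY\equiv J\pmod2,$$
where $J$ is alternating, has rank $\gg N$, and is determined by the base frame. The model $B_0+\Xi$ therefore still applies.

Formula (6.1) now holds if $J$ vanishes on $\mathcal K_1$, and the probability is zero otherwise. A proportion $2^{-e(e-1)/2}+o(1)$ of the subspaces satisfy this condition. So $m_e$ becomes $2^{-ue}/|\mathrm{GL}_e(\mathbb F_2)|$, and Möbius inversion gives the stated $p(d)$.

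Choose pivot rows and pivot columns separately. Let $b$ be the $(d+u)\times d$ Schur complement, and let $W$ be the corresponding basis of the whole left kernel. Use the patterns $(V_P,W_P)$. A combination of their coordinates has the form $x+y$, with $x$ in the kernel and $y$ in the left kernel. The counts in Lemma 11 show that it is balanced. In the case where $x$ and $y$ have equal main parts, $x^TJ$ is again a combination of side rows.

For $k\geq1$, we have $\Delta b\equiv2^kW^TZV\pmod{2^{k+1}}$. Choose $i\in I_3$ with pattern $(0,W_i)$, choose $j\in I_1$ with pattern $(V_j,0)$, and add $k$ indices in $I_1$ with pattern zero. Then $\Delta b\equiv2^kZ_{ij}W_i^TV_j$. As in Case 1 of §7.2, $b$ equidistributes among the matrices divisible by 2. Lemma 14 completes the proof. ∎

### 9.3. The corollaries

*Proof of Corollary 2.* Prescribe at infinity the character of $F_\infty(\sqrt t)$. The resulting characters correspond to the monic squarefree polynomials of odd degree. Those of degree $2g+1$ form a proportion bounded away from zero among those of degree at most $2g+1$. So Theorem 1 gives convergence in distribution.

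For the moments, let $M$ be Haar random in $\mathcal H(N,0)$. The Möbius inversion of §6.1 gives $P_0(d\mid N)\to p(d)$. By Lemma 14, $\mathrm{coker}\,M$ converges to the same limit.

Let $H=\bigoplus_i\mathbb Z/2^{a_i}$ with $a_1\geq a_2\geq\cdots$, and fix a surjection $\mathbb Z_2^N\to H$. After a change of basis, it kills the rows of $M$ exactly when column $i$ is divisible by $2^{a_i}$ for each $i$. This has probability
$$|H|^{-N}\prod_{i<j}2^{\min(a_j,\xi)}=|H|^{-N}\,|\wedge^2(H/2^\xi H)|.$$
There are $(1+o(1))|H|^N$ surjections. The same calculation for the subgroups of $H\times H$ bounds the second moments, so we may pass to the limit. ∎

*Proof of Corollary 3.* For $\xi=1$, the group $\mathcal H(d,1)$ consists of all matrices divisible by $\pi$. Counting submodules of $R^d$ with quotient $A$, and their generating tuples, shows that the cokernel is $A$ with probability
$$\frac{\ell^{ud}|\mathrm{GL}_d(\mathbb F_\ell)|}{|A|^u|\mathrm{Aut}_RA|}\prod_{i=u+1}^{u+d}(1-\ell^{-i}).$$
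Multiplying by $p(d)$ gives the formula. ∎
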